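\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\bool}{\{0,1\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\AC}{\mathbf{AC}^0}
\newcommand{\TC}{\mathbf{TC}^0}
\newcommand{\NC}{\mathbf{NC}^1}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\code}[1]{\langle #1\rangle}
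\renewcommand{\epsilon}{\varepsilon}

\title{Average-case complexity of positive circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how well positive (i.e.\ negation-free) circuits can approximate monotone Boolean functions under the uniform distribution. On any one slice of the cube, negation can be traded for threshold functions at polynomial cost. This is the idea behind positive simulations in proof complexity, such as that of Das and Delkos for branching programs. It has been an open problem whether negation is similarly dispensable for uniformly random inputs.

Our main result is that it is not. For every $\epsilon>0$ there is a $\delta>0$ and an explicit monotone function in $\NC$ that agrees with each positive circuit of size $2^{n^\delta}$ on at most a $\frac12+n^{-1/2+\epsilon}$ fraction of inputs. The exponent $-\frac12$ is optimal. The proof uses a gadget resembling the positive treatment of negative literals, exploiting the way it degenerates above its slice. As a consequence, we obtain a monotone function in $\AC$ that no polynomial-size positive circuit approximates, of whatever depth, answering a question of Kalai.
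\end{abstract}

\section{Introduction}

\emph{Monotone complexity} asks what is lost when negation is removed from a model of computation. In the worst case, a great deal is lost. Razborov showed that perfect matching has no polynomial-size $\neg$-free circuits \cite{Raz85}, and Tardos gave an exponential gap \cite{Tar88}. Okol'nishnikova, and independently Ajtai and Gurevich, found monotone functions in $\AC$ with no $\neg$-free $\AC$ circuits \cite{Oko82,AG87}. Recently Cavalar, G\"o\"os, Riazanov, Sofronova and Sokolov proved an exponential lower bound for matching, and separated $\AC$ from $\neg$-free circuits of arbitrary depth \cite{CGRSS25}.

There is, however, one setting where nothing is lost. On a \emph{slice}, i.e.\ among the inputs with exactly $k$ ones, the literal $\neg p$ says that at least $k$ of the other variables are true. Berkowitz used this to remove negations from circuits \cite{Ber82}, and Atserias, Galesi and Pudl\'ak used it to remove them from proofs \cite{AGP02}. Das and Delkos carried the method over to proofs about branching programs \cite{DD25}. They put decisions into a positive normal form, in which negative literals are variables in their own right. They then interpret these variables on one slice at a time, and finally run through all the thresholds.

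In this work we consider the \emph{uniform distribution}, which is essentially a mixture of $O(\sqrt n)$ slices. The worst-case lower bounds above say nothing about it, since they compare accepted and rejected inputs of very different Hamming weights. Two questions arise.
\begin{enumerate}
\item Is some explicit monotone function hard to approximate by polynomial-size $\neg$-free circuits, under the uniform distribution or any other product distribution?
\item Can such a function be \emph{easy} for circuits with negation?
\end{enumerate}
For slices, the answer to (2) is no, and a positive answer to (1) would be a lower bound for general circuits. For product distributions, Rossman answered the analogue of (1) for $\neg$-free \emph{formulas} \cite{Ros15}, leaving circuits open. His hard function is not known to have small formulas with negation, so it gives no gap even in that model. Kalai posed (2) for constant depth, asking whether the Ajtai--Gurevich theorem survives approximation \cite{Kal10}. Blais, H\r{a}stad, Servedio and Tan studied the case of depth two \cite{BHST14}.

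\subsection{Contribution}
We answer both questions affirmatively. Our main result, Theorem~\ref{thm:main}, gives explicit monotone functions $F_n$ in $\NC$ such that
\[
\Pr_{x\in\bool^n}[\,C(x)=F_n(x)\,]\ \le\ \tfrac12+n^{-1/2+\epsilon}
\]
for every $\neg$-free circuit $C$ of size at most $2^{n^\delta}$. This is tight up to $\epsilon$: every monotone function has agreement $\frac12+\Omega(\log n/\sqrt n)$ with a constant, a variable or majority \cite{OW13}.

Scaling down, we answer Kalai's question with no restriction on the depth of the approximating circuit (Corollary~\ref{cor:ac0}). We also show that about $\frac12\log n$ negations are necessary and sufficient for approximating $F_n$ efficiently (Corollary~\ref{cor:neg}).

The main new step is a reduction from the worst case to the uniform distribution. It uses a gadget resembling the positive normal form of \cite{DD25} for a complete decision tree. On its slice the gadget selects a single leaf, while at the top of the cube it selects all leaves at once. For a simulation, this degeneration is something to be worked around. For us it is what allows a hard instance to be hidden among independent random bits.\subsection{Relation to earlier techniques}
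Our worst-case bound uses Razborov's approximation method \cite{Raz85}, in the version with spread families developed in \cite{Ros14,ALWZ21,CKR22}. Applying that version to matchings is the idea of \cite{CGRSS25}, but we need much sparser rejected inputs than those used there. Comparing a planted structure with added noise over a common random background goes back to Rossman's work on cliques \cite{Ros14}. The final amplification step is due to Impagliazzo \cite{Imp95} and O'Donnell \cite{OD04}, and was applied to $\neg$-free circuits in \cite{Ros15}. We include its proof for completeness.

\subsection{A convention on terminology}
Following \cite{AG87,DD25}, we call a \emph{function} `monotone' and a \emph{circuit} `positive'. Thus positive circuits are what much of the literature calls monotone circuits. All logarithms are to base $2$.

\section{Preliminaries on circuits and approximation}

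A \emph{circuit} is built from variables and the constants $0,1$ using binary $\wedge$ and $\vee$ gates and unary $\neg$ gates. Its \emph{size} is its number of gates, and it is \emph{positive} if it has no $\neg$ gate. Substituting constants or variables for the inputs of a positive circuit gives a positive circuit that is no larger. We use the standard classes $\AC\subseteq\TC\subseteq\NC$. A family of functions in one of these classes is \emph{explicit} if its circuits can be constructed in polynomial time.

We write $\Th_k(\mathbf p)$ for the function that is true when at least $k$ of the variables in the list $\mathbf p$ are true. By the recurrence
\[
\Th_k(p,\mathbf p)=\Th_k(\mathbf p)\vee(p\wedge \Th_{k-1}(\mathbf p)),
\]
the thresholds of $n$ variables have positive circuits of size $O(n^2)$.

\begin{definition}[Hardness]
The \emph{agreement} of a circuit $C$ with a function $f$ is $\Pr[C(x)=f(x)]$, where $x$ is uniform unless stated otherwise. We say that $f$ is \emph{$(S,\rho)$-hard} if every positive circuit of size at most $S$ has agreement at most $1-\rho$ with $f$.
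\end{definition}

We shall use the following standard fact twice.

\begin{lemma}[Majority vote]\label{lem:vote}
Let $Y\subseteq\bool^n$ and $f:Y\to\bool$. Let $C$ be a random positive circuit of size at most $S$ such that $\Pr[C(y)=f(y)]\ge\frac12+\eta$ for each $y\in Y$. Then some positive circuit of size $O(kS+k^2)$, where $k=O(n/\eta^2)$, agrees with $f$ on all of $Y$.
\end{lemma}
\begin{proof}
Take the majority of an odd number $k\ge n/\eta^2$ of independent copies of $C$. By Hoeffding's inequality it errs on a given $y$ with probability at most $e^{-2\eta^2k}<2^{-n}$. Hence some choice of the copies errs nowhere on $Y$.
\end{proof}

\section{Slices and positive selectors}

In this section we recall how negation is removed on a slice, and introduce a related gadget.

\subsection{Negation on a slice}

\begin{proposition}[\cite{Ber82,Fis75}]\label{prop:slice}
Let $f:\bool^n\to\bool$ have a circuit of size $S$.
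\begin{enumerate}
\item On any one slice, $f$ is computed by a positive circuit of size polynomial in $S$ and $n$.
\item On any union of $w$ slices, $f$ is computed by a circuit of size polynomial in $S$ and $n$ with $\lceil\log(w+1)\rceil$ negations.
\end{enumerate}
\end{proposition}
\begin{proof}
Push the negations to the inputs and replace each $\neg p_i$ by $\Th_k$ of the variables other than $p_i$. The resulting circuit $C_k$ is correct on slice $k$. For (2), take the disjunction of $C_k\wedge\Th_k\wedge\neg\Th_{k+1}$ over the $w$ given values of $k$. By \cite{Fis75}, any $w$ bits can be negated simultaneously in polynomial size using $\lceil\log(w+1)\rceil$ negations.
\end{proof}

Note what happens above slice $k$. There every substitute for a negative literal is true, so $C_k$ can see both $p_i$ and `$\neg p_i$' as true at once.

\subsection{Selectors}
The normal form of \cite{DD25} writes the decision `if $p$ then $B$ else $A$' as, in effect, $(\bar p\wedge A)\vee(p\wedge B)$, where $\bar p$ is a new variable. Our gadget resembles this form for the complete decision tree on $p_1,\dots,p_b$, and records when each leaf is reached.

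\begin{definition}[Addresses and ports]
An \emph{address} is an assignment to the $2b$ variables $p_1,\bar p_1,\dots,p_b,\bar p_b$. A \emph{port} is a string $c\in\bool^b$. Its \emph{code} $\code c$ is the address with $p_i=c_i$ and $\bar p_i=1-c_i$ for all $i$. An address $a$ \emph{opens} the port $c$ if $\code c\le a$ coordinatewise.
\end{definition}

\begin{example}[Below, on and above the slice]
All codes lie on slice $b$. The all-zero address opens no port, the code $\code c$ opens only $c$, and the all-one address opens all $2^b$ ports.
\end{example}

\begin{observation}[Random addresses]\label{obs:addr}
Set each variable of an address to $1$ independently with probability $\frac14$.
\begin{enumerate}
\item Each address has probability at least $16^{-b}$, and each code has probability $(3/16)^b$.
\item A given port is open with probability $4^{-b}$.
\item Two independent uniformly random ports are both open with probability $\bigl(\frac12\cdot\frac14+\frac12\cdot\frac1{16}\bigr)^b=(5/32)^b$.
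\end{enumerate}
\end{observation}

The point of (1) is that the probability of \emph{all} ports being open is only polynomially small in the number of ports. If ports opened independently, it would be exponentially small.

\section{The worst case: matchings and star forests}\label{sec:worst}

We now prove the lower bound that we shall later transfer to the uniform distribution.

\begin{notation}\label{not:params}
Let $\ell$ be a sufficiently large even integer, and put
\[
K=\ell^6,\qquad s=\ell^3K=\ell^9,\qquad h=2s+1,\qquad m=\ell^{32}.
\]
In this section a \emph{graph} is a subset of $U=[m]\times[m]$, viewed as a bipartite graph with $m$ left and $m$ right vertices. Circuits have one variable for each edge in $U$. An \emph{$h$-matching} is a graph consisting of $h$ disjoint edges. A \emph{star forest} is a graph consisting of $2s$ vertex-disjoint stars with $K$ leaves each, of which $s$ are centred on the left and $s$ on the right.
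\end{notation}

A star forest has far more edges than an $h$-matching, but its matching number is only $2s<h$.

\begin{theorem}\label{thm:worst}
Any positive circuit that accepts all $h$-matchings and rejects all star forests has size at least $2^\ell$.
\end{theorem}

\subsection{Summary of proof structure}
We first show that random stars hit any fixed set of edges about as well as independent random edges do. It is here that we need stars centred on both sides. We deduce that random stars contain a member of any `spread' family of small graphs. The approximation method then applies in the usual way.

A \emph{random left star} is obtained by choosing a left vertex and then $K$ right vertices, all uniformly and independently, and joining the former to the latter. Random right stars are defined symmetrically. A \emph{batch} is the union of $K$ random left stars and $K$ random right stars, all independent. Finally, $N$ is the union of $\ell^3$ independent batches.

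To form $N$ we draw $s+sK$ vertices on each side. If these are distinct then $N$ is a star forest, so
\begin{equation}\label{eq:forest}
\Pr[N\text{ is a star forest}]\ \ge\ 1-(s+sK)^2/m\ \ge\ \tfrac12 .
\end{equation}

\subsection{From stars to independent edges}
Let $W$ contain each edge of $U$ independently with probability
\[
\pi=\frac{K^2}{8\ell m^2}.
\]

\begin{lemma}[Hitting]\label{lem:hit}
For a batch $B$ and any $E\subseteq U$,
\[
\Pr[B\cap E=\emptyset]\ \le\ \Pr[W\cap E=\emptyset]+\frac1{4\ell}.
\]
\end{lemma}
\begin{proof}
Let $p_L$ and $p_R$ be the probabilities that a random left star and a random right star, respectively, meet $E$. For a vertex $v$, let $d_v$ be its degree in $E$ divided by $m$. Call $v$ \emph{heavy} if $d_v\ge1/K$, and \emph{light} otherwise. A random star centred at $v$ meets $E$ with probability
\[
1-(1-d_v)^K\ \ge\ \tfrac12\min(1,Kd_v).
\]
Averaging over $v$, at most $2p_Lm$ left vertices are heavy, and at most $2p_Lm^2/K$ edges of $E$ have a light left end. The same holds on the right. Each edge of $E$ has either two heavy ends or a light end, so
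\[
|E|/m^2\ \le\ 4p_Lp_R+2(p_L+p_R)/K .
\]
Writing $x=K(p_L+p_R)$, this gives $K^2|E|/m^2\le x(x+2)$.

Now $\Pr[B\cap E=\emptyset]=(1-p_L)^K(1-p_R)^K\le e^{-x}$. If $x+2\ge4\ell$ then this is at most $1/(4\ell)$, and we are done. Otherwise, since $\pi\le\frac12$,
\[
\Pr[W\cap E=\emptyset]\ \ge\ e^{-2\pi|E|}\ \ge\ e^{-x(x+2)/(4\ell)}\ \ge\ e^{-x}.\qedhere
\]
\end{proof}

\subsection{From independent edges to spread families}
Put $r=8\ell/\pi=64\ell^2m^2/K^2$. A nonempty family $\mathcal A$ of graphs is \emph{spread} if each nonempty $Y\subseteq U$ is contained in at most $r^{-|Y|}|\mathcal A|$ of its members.

\begin{lemma}[Spread families]\label{lem:spread}
Let $\mathcal A$ be a spread family of graphs with exactly $j$ edges, where $1\le j\le\ell$. The probability that $N$ contains no member of $\mathcal A$ is at most $2^{-\ell^2}$.
\end{lemma}
\begin{proof}
Order the edges of each member arbitrarily, as $(e_1,\dots,e_j)$. Say that a sequence of graphs $S_1,\dots,S_j$ \emph{captures} this member if $e_i\in S_i$ for all $i$.

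Let $W_1,\dots,W_j$ be independent copies of $W$, and let $Z$ count the members they capture, so that $\E Z=|\mathcal A|\pi^j$. Two members that agree in exactly the positions $I\subseteq[j]$ are both captured with probability $\pi^{2j-|I|}$. For $I\neq\emptyset$, at most $r^{-|I|}|\mathcal A|$ members agree on $I$ with a given one. Hence, by Chebyshev's inequality,
\[
\Pr[Z=0]\ \le\ \frac{\Var Z}{(\E Z)^2}\ \le\ \sum_{\emptyset\ne I\subseteq[j]}(r\pi)^{-|I|}\ =\ \Bigl(1+\frac1{8\ell}\Bigr)^j-1\ \le\ \frac14 .
\]

Now replace the $W_i$ by independent batches, one at a time. Once all graphs but the $i$th are fixed, some member is captured just if the $i$th graph meets a certain fixed set of edges. So, by Lemma~\ref{lem:hit}, each replacement increases the probability of capturing nothing by at most $1/(4\ell)$.

It follows that a union of $\ell$ batches contains a member of $\mathcal A$ with probability at least $\frac12$. The graph $N$ consists of $\ell^2$ independent such unions.
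\end{proof}

A family $\mathcal D$ of graphs \emph{accepts} a graph $y$ if some member of $\mathcal D$ is contained in $y$. We call $\mathcal D$ \emph{thin} if, for each $j\ge1$, it has at most $r^j$ members with $j$ edges.

\begin{lemma}[Thinning]\label{lem:thin}
For each family $\mathcal D$ of graphs with at most $\ell$ edges, there is a thin family $\mathcal D'$ of such graphs which accepts everything that $\mathcal D$ accepts, and satisfies
\[
\Pr[\mathcal D'\text{ accepts }N\text{ and }\mathcal D\text{ does not}]\ \le\ 2^{-\ell-1}.
\]
\end{lemma}
\begin{proof}
Suppose that the set $\mathcal D_j$ of members with $j$ edges has size greater than $r^j$. Choose an inclusion-maximal $Z\subseteq U$ that is contained in at least $r^{-|Z|}|\mathcal D_j|$ members of $\mathcal D_j$. Such a $Z$ exists, since $\emptyset$ has this property. As $r^{-|Z|}|\mathcal D_j|>1$, at least two members contain $Z$, and so $|Z|<j$. By maximality, the family
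\[
\mathcal A=\{A\setminus Z: Z\subseteq A\in\mathcal D_j\}
\]
is spread.

Replace the members of $\mathcal D_j$ that contain $Z$ by $Z$ itself. Every accepted graph remains accepted. A newly accepted graph contains $Z$ but no member of $\mathcal A$, so by Lemma~\ref{lem:spread} the probability that $N$ is newly accepted is at most $2^{-\ell^2}$.

Each such step reduces the number of members, so we reach a thin family after at most $(m^2+1)^\ell$ steps. Finally, $(m^2+1)^\ell2^{-\ell^2}\le2^{-\ell-1}$ for large $\ell$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Let $M$ be a uniformly random $h$-matching. It contains a given set of $j$ edges with probability at most $(h/(m-h)^2)^j\le(2h/m^2)^j$. Also $2hr/m^2=128\ell^2h/K^2\le\frac14$ for large $\ell$. So, for any thin family and any $j\ge1$,
\begin{equation}\label{eq:thin}
\Pr[M\text{ contains a member with }j\text{ edges}]\ \le\ 4^{-j}.
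\end{equation}

Let $C$ be a circuit as in the statement, of size $S$. To each node of $C$ we assign a thin family of graphs with at most $\ell/2$ edges. The constants $0$ and $1$ receive $\emptyset$ and $\{\emptyset\}$, and the variable for an edge $e$ receives $\{\{e\}\}$. At a gate whose inputs have received $\mathcal D_1$ and $\mathcal D_2$, we proceed as follows.
\begin{enumerate}
\item Form $\mathcal D_1\cup\mathcal D_2$ for an $\vee$ gate, or $\{A_1\cup A_2:A_1\in\mathcal D_1,\,A_2\in\mathcal D_2\}$ for an $\wedge$ gate. This computes the gate exactly.
\item Apply Lemma~\ref{lem:thin}. This only adds accepted graphs, and it adds $N$ with probability at most $2^{-\ell-1}$.
\item Delete all members with more than $\ell/2$ edges. This only removes accepted graphs. By \eqref{eq:thin}, it removes $M$ with probability at most $\sum_{j>\ell/2}4^{-j}=2^{-\ell}/3$.
\end{enumerate}
Let $\mathcal D$ be the family at the output. Since $C$ is positive, a graph accepted by $\mathcal D$ but not by $C$ was added in step (2) at some gate. Likewise, a graph accepted by $C$ but not by $\mathcal D$ was removed in step (3) at some gate.

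If $\emptyset\in\mathcal D$ then $\mathcal D$ accepts everything, and \eqref{eq:forest} gives $S\cdot2^{-\ell-1}\ge\frac12$. Otherwise, by \eqref{eq:thin}, $\mathcal D$ accepts $M$ with probability at most $\frac13$, and so $S\cdot2^{-\ell}/3\ge\frac23$. In both cases $S\ge2^\ell$.
\end{proof}

\section{From the worst case to the uniform distribution}\label{sec:uniform}

From now on $b$ is a sufficiently large even integer and $\ell=2\lfloor2^{b/1000}\rfloor$. The parameters $K,s,h,m$ are as in Notation~\ref{not:params}, so that $m\le2^{b/30}$. In this section $o(1)$ denotes a quantity that depends only on $b$ and tends to $0$.

\begin{theorem}\label{thm:mild}
There is an explicit family of monotone functions $f_b$ in $\TC$, on $\Theta(b\,2^{12b})$ variables, such that $f_b$ is $(2^{\ell/2},\,2^{-5b}/20)$-hard.
\end{theorem}

\subsection{Summary of proof structure}
The function $f_b$ compares the matching number of a sparse random graph with a threshold. We would like to plant in that graph either an $h$-matching or a star forest, by a monotone operation that hardly changes the distribution. In a sparse graph with independent edges this is impossible, since a star with $K$ leaves would be conspicuous.

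We therefore equip each vertex with a selector. The ends of a planted matching edge, and the leaves of a planted star, get addresses on the slice. The centre of a star gets the all-one address, which dominates all of these. Such centres occur often enough by chance to hide the planted ones.

Planting raises the matching number by at least $h$ in one case and by at most $2s<h$ in the other. We then run through all the thresholds, one of which must separate the two cases.

\subsection{The hard function}
Put
\[
q=2^b,\qquad V=2^{5b},\qquad \zeta=2^{-9b/2},\qquad\text{so that}\qquad Vq^2\zeta=2^{5b/2}.
\]
Let $L$ and $R$ be disjoint sets of $V$ vertices each.

\begin{definition}[Networks]
A \emph{wire} is a tuple $(u,c,v,c')$, where $u\in L$, $v\in R$, and $c,c'$ are ports. We think of it as joining port $c$ of $u$ to port $c'$ of $v$. A \emph{network} $x$ consists of an address for each vertex, together with one bit for each wire saying whether it is \emph{present}.

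The graph $G(x)$ on $L\cup R$ has an edge $uv$ if some present wire joins an open port of $u$ to an open port of $v$. We write $\nu(x)$ for the matching number of $G(x)$. We call $x$ \emph{tame} if $G(x)$ is a forest containing no path with $30$ edges.

Under the product distribution $\PP$ on networks, each address variable is $1$ with probability $\frac14$, and each wire is present with probability $\zeta$.
\end{definition}

\begin{definition}[The function $f_b$]
For a network $x$ and a number $t\in\{0,\dots,2V-1\}$, written with $5b+1$ bits, put
\[
f(x,t)=1\quad\iff\quad x\text{ is not tame, \ or \ }\nu(x)+t\ge2V .
\]
We obtain $f_b$ from $f$ by replacing each address variable by a conjunction of $2$ fresh variables, and each wire variable by a conjunction of $9b/2$ fresh variables.
\end{definition}

Thus a uniformly random input to $f_b$ determines a network $x\sim\PP$ and an independent uniform $t$. There are $V^2q^2=2^{12b}$ wires, so $f_b$ has $\Theta(b\,2^{12b})$ variables.

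\begin{proposition}\label{prop:easy}
The functions $f_b$ are monotone, and form an explicit family in $\TC$.
\end{proposition}
\begin{proof}
The graph $G(x)$ grows with $x$. Hence $\nu(x)$ and failure of tameness are monotone in $x$, and of course $t$ is monotone in its bits.

The graph $G(x)$ is computable in $\AC$. So is tameness, since it is enough to exclude paths with $30$ edges and cycles with at most $30$ edges. In a tame network each component is a tree of bounded diameter, so in $\AC$ we can root it at its least vertex.

Working up from the leaves, mark a vertex if it has an unmarked child. This takes a bounded number of rounds. The marked vertices cover all edges, and each of them can be matched to an unmarked child. So their number is exactly $\nu(x)$. Counting them and comparing with $2V-t$ is in $\TC$.
\end{proof}

\begin{lemma}[Tameness]\label{lem:tame}
A network $x\sim\PP$ is tame with probability $1-o(1)$.
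\end{lemma}
\begin{proof}
Let $\beta=Vq^2\zeta\cdot(5/32)^b=(25/32)^{b/2}\le2^{-0.17b}$. A path with $k$ edges is witnessed by its vertices, for which there are at most $2V^{k+1}$ choices, and by two ports for each edge, for which there are $q^{2k}$ choices. Its $k$ wires must be present, and the chosen ports must be open. Averaging over the ports with Observation~\ref{obs:addr}, the expected number of witnesses is at most
\[
2V^{k+1}\,q^{2k}\,\zeta^k\,(5/32)^{b(k-1)}\,(4^{-b})^2\ \le\ 2V\beta^k .
\]
For $k=30$ this is at most $2\cdot2^{-0.1b}$. In the same way, the expected number of cycles with $k$ edges is at most $\beta^k$, and $\sum_{k\ge4}\beta^k=o(1)$.
\end{proof}

\subsection{`Planting' graphs in networks}

\begin{definition}[Planting]\label{def:plant}
A \emph{placement} $\sigma$ consists of injections $[m]\to L$ and $[m]\to R$, together with two ports for each $e\in U$, one for each end. It thus assigns a wire to every $e\in U$. The $2m$ vertices in the images of the injections are its \emph{hosts}. A random placement is always uniform, and independent of everything else.

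Given a network $x$, a placement $\sigma$ and a graph $y\subseteq U$, we obtain the network $x^y$ from $x$ as follows. We make the wire of each $e\in y$ present. We then overwrite the address of each host, according to its degree in $y$:
\begin{itemize}
\item for degree $0$, by the all-zero address;
\item for degree $1$, by $\code c$, where $c$ is its port on its unique edge;
\item for degree at least $2$, by the all-one address.
\end{itemize}
\end{definition}

\begin{observation}[Planting is positive]\label{obs:positive}
For fixed $x$ and $\sigma$, the map $y\mapsto x^y$ has a positive circuit of size $O(bm^3)$.
\end{observation}

Indeed, each address variable of a host is the disjunction of some of the edge variables at that host with $\Th_2$ of all of them. Every other coordinate of $x^y$ is a constant or a single edge variable.

The next lemma is the heart of the reduction.

\begin{lemma}[Planting is invisible]\label{lem:invisible}
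Let $y$ be an $h$-matching or a star forest. For $x\sim\PP$ and a random placement, the distribution of $x^y$ is within total variation distance $o(1)$ of $\PP$.
\end{lemma}
\begin{proof}
For fixed $\sigma$, the network $x^y$ is distributed as $\PP$ conditioned on an event $E_\sigma$. This event prescribes the addresses of the hosts and the presence of the wires of $y$. So the density of $x^y$ with respect to $\PP$ is $\Lambda=\E_\sigma[\mathbf 1_{E_\sigma}/\PP(E_\sigma)]$, and
\[
\E_\PP[\Lambda^2]=\E_{\sigma,\sigma'}\left[\frac{\PP(E_\sigma\cap E_{\sigma'})}{\PP(E_\sigma)\,\PP(E_{\sigma'})}\right]
\]
for independent placements $\sigma,\sigma'$. The ratio in brackets is $0$ if the two events conflict. Otherwise it is the product of the reciprocal probabilities of those addresses and wires that both events prescribe.

Regard each edge of a matching as a star centred at its left end. The $2m$ vertices of $y$ then divide into \emph{leaves} and \emph{non-leaves}, the latter being the centres and the isolated vertices. Each edge belongs to exactly one leaf, and each leaf is given a code as its address.

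Fix $\sigma$. Say that a vertex of $y$ \emph{collides} if $\sigma'$ sends it to a host of $\sigma$. By Observation~\ref{obs:addr}, the ratio is at most a product with one factor for each vertex of $y$, namely:
\begin{itemize}
\item $1$ for a vertex that does not collide;
\item $(16/3)^b/\zeta$ for a colliding leaf whose wire under $\sigma'$ is also prescribed by $E_\sigma$;
\item $16^b$ for any other colliding vertex.
\end{itemize}
Note that this accounts for all common wires, since the leaf of a common wire necessarily collides.

Now reveal $\sigma'$ one vertex at a time. Start with the non-leaves, and then reveal each leaf together with the two ports of its edge. At each step the new image is uniform among at least $V/2$ vertices, so the vertex collides with conditional probability at most $2m/V$.

For a leaf, the image of its centre is already known, and $E_\sigma$ prescribes at most $m$ wires at that image. Each of these determines the other end and both ports. So the second case has conditional probability at most $m\cdot(2/V)\cdot q^{-2}$.

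Hence, whatever has been revealed earlier, each factor has conditional expectation at most
\[
1+\frac{2m\,16^b}{V}+\frac{2m\,(16/3)^b}{Vq^2\zeta}\ =\ 1+2m\,2^{-b}+2m\,(8/9)^{b/2}\ \le\ 1+4m\,2^{-0.08b}.
\]
There are $2m$ factors and $m\le2^{b/30}$, so
\[
\E_\PP[\Lambda^2]\ \le\ \exp(8m^2\,2^{-0.08b})\ =\ 1+o(1).
\]
The total variation distance is $\frac12\E_\PP|\Lambda-1|\le\frac12\sqrt{\E_\PP[\Lambda^2]-1}=o(1)$.
\end{proof}

Although neither planting is visible on its own, the two can be told apart over a common background. Given $x$ and $\sigma$, define
\[
t^*=2V-\nu(x^\emptyset)-h .
\]
This lies in $\{0,\dots,2V-1\}$, and it does not depend on $y$.

\begin{lemma}[Separating threshold]\label{lem:sep}
Let $x\sim\PP$ and let $\sigma$ be a random placement.
\begin{enumerate}
\item If $y$ is an $h$-matching, then always $f(x^y,t^*)=1$.
\item If $y$ is a star forest, then $f(x^y,t^*)=0$ with probability $1-o(1)$.
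\end{enumerate}
\end{lemma}
\begin{proof}
The hosts are isolated in $G(x^\emptyset)$, and the graphs $G(x^y)$ and $G(x^\emptyset)$ agree away from the hosts. Moreover, $G(x^y)$ contains a copy of $y$ on the hosts. So for an $h$-matching we have $\nu(x^y)\ge\nu(x^\emptyset)+h$, which proves (1).

For (2), each planted leaf has just one open port. Any edge at this leaf, other than its planted edge, must use a wire at that port which is already present in $x$. The expected number of such wires leading to an open port of a non-host is at most $Vq\zeta\,4^{-b}=2^{-b/2}$. The expected number leading to any port of a host is at most $mq\zeta=m\,2^{-7b/2}$.

There are at most $2m$ leaves, so with probability $1-o(1)$ no leaf has an additional edge. In that case every edge of $G(x^y)$ outside $G(x^\emptyset)$ meets one of the $2s$ centres, whence
\[
\nu(x^y)\ \le\ \nu(x^\emptyset)+2s\ <\ 2V-t^* .
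\]
Finally, $x^y$ is tame with probability $1-o(1)$, by Lemmas~\ref{lem:tame} and~\ref{lem:invisible}.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:mild}]
By Proposition~\ref{prop:easy}, only hardness remains to be shown. Suppose that a positive circuit of size at most $2^{\ell/2}$ computes $f_b$ with error less than $1/(20V)$.

We first remove the conjunctions. For each variable $x_i$ of a network, choose a string $u$ uniformly among the assignments to the corresponding block of fresh variables that are not all ones. Substitute $u_j\vee x_i$, which is either $1$ or $x_i$, for the $j$th variable of the block. If $x\sim\PP$ then the resulting blocks are uniform and independent, and their conjunctions are the $x_i$. Fixing the best choice of the strings $u$, we get a positive circuit $C$ of size at most $2^{\ell/2}$ with
\[
\Pr_{x\sim\PP,\ t}[\,C(x,t)\ne f(x,t)\,]<\frac1{20V}.
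\]

Call a network $x$ \emph{bad} if $C(x,t)\neq f(x,t)$ for some $t$. Summing over all $2V$ thresholds, a network $x\sim\PP$ is bad with probability less than $\frac1{10}$.

Now choose $x\sim\PP$ and a random placement, and consider the random circuit
\[
D(y)=C(x^y,t^*).
\]
By Observation~\ref{obs:positive} it is positive, of size at most $2^{\ell/2}+O(bm^3)$. Let $y$ be an $h$-matching or a star forest. By Lemma~\ref{lem:invisible}, the network $x^y$ is bad with probability at most $\frac1{10}+o(1)$. So by Lemma~\ref{lem:sep}, with probability at least $\frac34$, the circuit $D$ accepts $y$ in the first case and rejects it in the second.

Lemma~\ref{lem:vote} now yields a positive circuit of size $2^{\ell/2}\cdot(bm)^{O(1)}<2^\ell$ that accepts all $h$-matchings and rejects all star forests. This contradicts Theorem~\ref{thm:worst}.
\end{proof}

\section{Near-optimal hardness and its consequences}\label{sec:amp}

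We now amplify Theorem~\ref{thm:mild} to obtain our main result.

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is a $\delta>0$ and an explicit family of monotone functions $F_n:\bool^n\to\bool$ in $\NC$ with the following property. For all sufficiently large $n$, every positive circuit of size at most $2^{n^\delta}$ has agreement at most $\frac12+n^{-1/2+\epsilon}$ with $F_n$.
\end{theorem}

The argument follows \cite{Imp95,OD04,Ros15}. We balance $f_b$, find a `hard core' for it, and then combine many independent copies by a noise-sensitive monotone function.

\subsection{A balanced hard core}
Let $f_b^*(u)=\neg f_b(\neg u)$ be the dual of $f_b$, where $\neg u$ is the bitwise complement. It is again monotone. On disjoint variables, define
\[
g(u,u',z)=\Maj\bigl(f_b(u),\,f_b^*(u'),\,z\bigr).
\]
Then $g$ is monotone, lies in $\TC$, and has at most $2^{13b}$ variables. It is balanced, since $\E g=\frac12(\E f_b+\E f_b^*)=\frac12$.

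For half of the assignments to $(u',z)$ we have $z\ne f_b^*(u')$, and then $g$ restricts to $f_b$. So $g$ is $(2^{\ell/2},\rho)$-hard, where $\rho=2^{-5b}/40$. Put $\eta=2^{-\ell/16}$.

\begin{lemma}[Hard core]\label{lem:core}
There are distributions $\mu_0$ on $g^{-1}(0)$ and $\mu_1$ on $g^{-1}(1)$, each with density at most $4/\rho$ relative to the uniform distribution, such that every positive circuit $C$ of size at most $2^{\ell/8}$ satisfies
\[
\E_{\mu_1}C-\E_{\mu_0}C\le4\eta .
\]
\end{lemma}
\begin{proof}
We claim that there is a distribution $\mu$ of density at most $1/\rho$ under which every such $C$ has agreement at most $\frac12+\eta$ with $g$.

If not, the minimax theorem gives a random such circuit whose expected agreement exceeds $\frac12+\eta$ under every distribution of density at most $1/\rho$. Consider the inputs on which it is correct with probability at most $\frac12+\eta$. They form a set of measure less than $\rho$, as otherwise we could take the uniform distribution on them. By Lemma~\ref{lem:vote}, some positive circuit of size $2^{\ell/4+O(b)}\le2^{\ell/2}$ is correct on all other inputs. This contradicts the hardness of $g$, and proves the claim.

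Applying the claim to the two constant circuits gives $\mu(g=1)=\frac12+\tau$ with $|\tau|\le\eta\le\frac14$. Let $\mu_i$ be $\mu$ conditioned on $g=i$, which has density at most $4/\rho$. The agreement of $C$ with $g$ under $\mu$ is
\begin{equation}\label{eq:adv}
\tfrac12+\tfrac12(\E_{\mu_1}C-\E_{\mu_0}C)+\tau\,(\E_{\mu_1}C+\E_{\mu_0}C-1).
\end{equation}
The last term is at least $-\eta$, and the lemma follows.
\end{proof}

\subsection{Combining independent copies}
Put $\gamma=\rho/2$, and write $\hat a=2a-1$ for a bit $a$. Given $A:\bool^k\to\bool$, choose $a\in\bool^k$ uniformly and \emph{hide} each coordinate independently with probability $\gamma$. The \emph{view} consists of the set of hidden positions and the values in all other positions. We define
\[
\mathrm{bias}(A)=\E\,\Bigl|\,\E\bigl[\widehat{A(a)}\bigm|\text{view}\bigr]\Bigr| .
\]

\begin{lemma}[Composition]\label{lem:compose}
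Let $A$ be monotone, and let $F(u_1,\dots,u_k)=A(g(u_1),\dots,g(u_k))$. Every positive circuit $C$ of size at most $2^{\ell/8}$ has agreement at most $\frac12+\frac12\mathrm{bias}(A)+2k\eta$ with $F$.
\end{lemma}
\begin{proof}
By the density bounds of Lemma~\ref{lem:core}, the uniform distribution is a mixture
\[
\tfrac\gamma2\,\mu_0+\tfrac\gamma2\,\mu_1+(1-\gamma)\,\lambda
\]
for some distribution $\lambda$, under which $g$ is still balanced. So we may sample each $u_i$ as follows. With probability $\gamma$, hide $i$, choose a uniform bit $a_i$, and draw $u_i\sim\mu_{a_i}$. Otherwise, draw $u_i\sim\lambda$ and put $a_i=g(u_i)$. In both cases $a_i=g(u_i)$.

If $i$ is hidden, let $u_i'$ be a fresh sample from $\frac12(\mu_0+\mu_1)$. Otherwise let $u_i'=u_i$. For $0\le j\le k$ put
\[
H_j=\E\bigl[\,\hat C(u_1',\dots,u_j',u_{j+1},\dots,u_k)\cdot\widehat{A(a)}\,\bigr].
\]
The agreement of $C$ with $F$ is $\frac12+\frac12H_0$. Given the view, $(u'_1,\dots,u'_k)$ is independent of the hidden bits, so $H_k\le\mathrm{bias}(A)$.

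It remains to show that $H_{j-1}-H_j\le4\eta$. Only the case when $j$ is hidden contributes. In this case, fix all the choices for the other blocks. Then $C$ restricts to a positive circuit $C'$ in block $j$. Since $A$ is monotone, $A(a)$ restricts either to a constant or to $a_j$. The conditional difference is $0$ in the former case, and $\E_{\mu_1}C'-\E_{\mu_0}C'\le4\eta$ in the latter.
\end{proof}

\begin{lemma}[A sensitive combiner, cf.\ \cite{OD04}]\label{lem:combiner}
For each sufficiently large $w$ there is an explicit positive formula $A$, with $k\le2^w(w/\gamma)^{O(1)}$ variables and depth $O(w+\log(1/\gamma))$, such that $\mathrm{bias}(A)=O(2^{-w/2})$.
\end{lemma}
\begin{proof}
First consider a complete tree of three-input majorities on distinct variables. For each node, let $\xi$ be the conditional expectation of its $\pm1$ value given the view. At a leaf, $\E\xi=0$ and $\E\xi^2=1-\gamma$. At an inner node,
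\[
\xi=\tfrac12(\xi_1+\xi_2+\xi_3-\xi_1\xi_2\xi_3),
\]
where the values $\xi_1,\xi_2,\xi_3$ at its children are independent.

So the mean remains $0$, and each level changes the second moment from $v$ to $(3v+v^3)/4$. While $v\ge\frac12$, this multiplies $1-v$ by at least $\frac{19}{16}$. Afterwards it multiplies $v$ by at most $\frac{13}{16}$. Hence $O(\log(w/\gamma))$ levels suffice to reach $v\le1/w$.

Let $J=\lfloor2^w\ln2\rfloor$. Let $A$ be a disjunction of $J$ conjunctions, each of $w$ such trees, all on disjoint variables. The conditional probability that $A(a)=0$, given the view, is
\[
Z=\prod_{j=1}^JY_j,\qquad\text{where}\qquad Y_j=1-\prod_{i=1}^w\frac{1+\xi_{ij}}2 .
\]
The $Y_j$ are independent and take values in $[0,1]$. They satisfy $\E Y_j=1-2^{-w}$ and $\Var Y_j=4^{-w}((1+v)^w-1)\le2\cdot4^{-w}$. Therefore $\E Z=\frac12+O(2^{-w})$, and
\[
\Var Z=\prod_j\E[Y_j^2]-\prod_j(\E Y_j)^2\le\sum_j\Var Y_j\le2\cdot2^{-w}.
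\]
We conclude that $\mathrm{bias}(A)=\E|1-2Z|=O(2^{-w/2})$.
\end{proof}

\subsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Compose the formula of Lemma~\ref{lem:combiner} with $g$, as in Lemma~\ref{lem:compose}. For $w\le2^b$, the result has at most $2^{w+\kappa b}$ variables, where $\kappa$ is an absolute constant. It is monotone, and has circuits of depth $O(w+b)$.

Put $d=\lceil\kappa/\epsilon\rceil$. Given $n$, take the largest even $b$ with $2^{(d+\kappa)b}\le n$, and let $w=db$. Let $F_n$ be the composition, padded with dummy variables. These do not help a circuit, since we may fix them to their best values. The family $F_n$ is explicit and lies in $\NC$.

With constants depending on $\epsilon$, we have $n=\Theta(2^{(d+\kappa)b})$. Since $d/(d+\kappa)\ge1-\epsilon$, it follows that $2^{-w/2}=O(n^{-1/2+\epsilon/2})$. Also $\ell/8\ge n^\delta$ for some $\delta>0$ and all large $n$. By Lemmas~\ref{lem:compose} and~\ref{lem:combiner}, a positive circuit of size at most $2^{n^\delta}$ has agreement with $F_n$ at most
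\[
\tfrac12+O(n^{-1/2+\epsilon/2})+2n\,2^{-\ell/16}\ \le\ \tfrac12+n^{-1/2+\epsilon}.\qedhere
\]
\end{proof}

\subsection{Constant depth and few negations}
Since our lower bound is exponential, we can scale it down to $\AC$ by padding, as is done for the worst case in \cite{CGRSS25}.

\begin{corollary}[Approximate Ajtai--Gurevich theorem]\label{cor:ac0}
For every constant $c\geq 1$ there is an explicit family of monotone functions in $\AC$ such that, for large $n$, every positive circuit of size at most $2^{(\log n)^c}$ has agreement at most $\frac12+(\log n)^{-c}$ with the function on $n$ variables.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $\epsilon=\frac14$. Take $F_{n'}$ on the first $n'=\lceil(\log n)^{c'}\rceil$ variables, where $c'=\max(4c,\,c/\delta)$. The lower bound is immediate.

The function has a circuit of size $(\log n)^{O(1)}$ and depth $O(\log\log n)$. Cut it into a constant number of layers of depth at most $\log\log n$. Each gate then depends on at most $\log n$ values from earlier layers or the input, and so has a DNF of polynomial size in them.
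\end{proof}

Finally, let us return to slices. The next result shows that, for $F_n$, Proposition~\ref{prop:slice} uses essentially the fewest negations possible. The passage from positive circuits to circuits with few negations is Rossman's \cite{Ros15}. For the corresponding worst-case question, see \cite{Kar26}.

\begin{corollary}[Negations needed on average]\label{cor:neg}
Let $\epsilon<\frac14$, and let $F_n$ and $\delta$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Every circuit of size at most $2^{n^\delta}$ with at most $(\frac12-2\epsilon)\log n$ negations has agreement at most $\frac12+O(n^{-\epsilon})$ with $F_n$.
\item Some polynomial-size circuit with $\frac12\log n+O(\log\log n)$ negations has agreement $1-o(1)$ with $F_n$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (2), apply Proposition~\ref{prop:slice} to the middle $\lceil\sqrt n\log n\rceil$ slices.

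For (1), put $\theta=n^{-1/2+\epsilon}$ and $\adv(C)=\E[C\mid F_n=1]-\E[C\mid F_n=0]$. Applying Theorem~\ref{thm:main} to the constants gives $|\E F_n-\frac12|\le\theta$. So, as in \eqref{eq:adv}, the agreement of any circuit $C$ with $F_n$ is within $\theta$ of $\frac12+\frac12\adv(C)$. In particular, $\adv(C)\le4\theta$ for positive $C$ of size at most $2^{n^\delta}$.

Every monotone function has nonnegative $\adv$, by Harris' inequality \cite{Har60}. Hence, by Strassen's theorem \cite{Str65}, there are jointly distributed $X_0\le X_1$ with $X_i$ uniform on $F_n^{-1}(i)$. For positive $C$ we then have $\Pr[C(X_0)\ne C(X_1)]=\adv(C)$.

Now let $C$ have $j$ negations. List the inputs of its negation gates in topological order, followed by its output. If $C(X_0)\ne C(X_1)$, consider the first node in the list whose values on $X_0$ and $X_1$ differ. On both inputs, it is computed by the positive circuit obtained by replacing the earlier negation gates by their common values. There are fewer than $2^{j+1}$ such circuits, so $\adv(C)\le2^{j+1}\cdot4\theta=O(n^{-\epsilon})$.
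\end{proof}

\section{Conclusions}
We have shown that the equivalence of positive and general circuits on a slice does not extend to the uniform distribution. There, a monotone function with small formulas can be almost uncorrelated with every positive circuit of size $2^{n^\delta}$. On one slice, the positive treatment of negative literals removes negation. Across slices, a similar gadget's degeneration lets us hide a worst-case problem in random bits.

Several questions remain. We have made no attempt to optimise $\delta$, which is very small. We also do not know whether the bound $n^{-1/2+\epsilon}$ can be lowered to $O(\log n/\sqrt n)$, matching \cite{OW13} exactly.

Finally, our hard function was designed for the purpose. It would be interesting to have the same kind of lower bound for the matching number of an ordinary sparse random graph. The stars in such a graph have at most logarithmic size, which is too small for the method of Section~\ref{sec:worst}.

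\end{document}
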